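\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\1{\mathbf 1}
\def\ep{\varepsilon}

\title[The constant in Roth's theorem]{The constant in Roth's theorem on irregularities of distribution, via heat kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Roth and Davenport, the least $L^2$ discrepancy of $N$ points in the unit square is of order $\sqrt{\log N}$. The known asymptotic lower and upper constants are $0.0515\ldots$ and $0.1760\ldots$. We prove that the least discrepancy is asymptotic to $c\sqrt{\log N}$ for a single constant $c$, and that $0.1241<c<0.1245$. In particular, symmetrized Fibonacci lattices are not asymptotically optimal. The lower bound comes from writing the discrepancy as an integral of Gaussian energies, as Petrache and Serfaty did for Coulomb and Riesz energies. In dimension $d$, the same method improves the known constant by a factor exponential in $d$.
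\end{abstract}

\maketitle

\section{Introduction}

\subsection{Roth's theorem and the main question}

Let $P$ be a finite family of points of $[0,1)^d$, $d\ge2$, with repetitions allowed. For $\lambda>0$, its discrepancy function is
\[
D_{P,\lambda}(x):=\#\big(P\cap[0,x_1)\times\dots\times[0,x_d)\big)-\lambda x_1\cdots x_d,\qquad x\in[0,1]^d.
\]
We write $D_P$ when $\lambda=\#P$, and set
\[
L_d(N):=\inf_{\#P=N}\|D_P\|_{L^2}.
\]
By continuity, requiring the points to be distinct does not change this infimum.

Roth \cite{roth} proved in 1954 that $L_d(N)$ is at least a constant times $(\log N)^{(d-1)/2}$. This order is attained, by Davenport \cite{dav} for $d=2$ and by Roth \cite{roth4} for all $d$. What remains is the constant.

\begin{ques}\label{q}
Does $L_2(N)/\sqrt{\log N}$ converge, and to what?
\end{ques}

To our knowledge, the best results are the following. Refining Roth's method of orthogonal functions, Hinrichs and Markhasin \cite{hm} proved
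\begin{equation}\label{HM}
\frac{L_d(N)}{(\log N)^{(d-1)/2}}\ge\frac{7}{27\cdot2^{2d-1}(\log2)^{(d-1)/2}\sqrt{(d-1)!}},
\end{equation}
which is $0.0389\ldots$ for $d=2$. In the plane, Hinrichs and Larcher \cite{hl} raised this to $0.0515\ldots$ for the lower limit and $0.0610\ldots$ for the upper limit. In the other direction, scrambled Hammersley sets achieve $0.1790\ldots$ \cite{fpps}. The record is held by the symmetrized Fibonacci lattices of Bilyk, Temlyakov and Yu \cite{bty}. Their constant is
\begin{equation}\label{BTY}
(30\sqrt5\log\varphi)^{-1/2}=0.176006\ldots,\qquad\varphi=\tfrac{1+\sqrt5}2
\end{equation}
(see also \cite{borda}), which makes this number the natural candidate for the limit.

We show that the limit exists, that it is smaller than \eqref{BTY}, and that its first three decimals are $0.124$.

\subsection{Discrepancy and heat kernels: definitions and motivations}

Let $\Pi$ be the operator which subtracts from a function on $[0,1]^d$ its mean in each variable in turn. It is the orthogonal projection onto the Fourier modes $k\in\Z^d$ with $k_1\cdots k_d\ne0$. The number $\|\Pi D_P\|_{L^2}$ is the \emph{extreme} $L^2$ discrepancy, which tests $P$ against all axis-parallel boxes. We denote by $L^{\rm ext}_d(N)$ its infimum over $\#P=N$. It is convenient to leave the number of points free as well, and to set
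\[
\mathcal E_d(\lambda):=\inf_P\|\Pi D_{P,\lambda}\|_{L^2}^2.
\]
Clearly
\begin{equation}\label{chain}
\mathcal E_d(N)\le L_d^{\rm ext}(N)^2\le L_d(N)^2.
\end{equation}

Two other classical quantities are given by exponential sums. Put $\widehat P(k)=\sum_{p\in P}e^{-2\pi ik\cdot p}$. The \emph{periodic} $L^2$ discrepancy in the plane is defined by
\[
L^{\rm per}(P)^2=\sum_{k\ne0}|\widehat P(k)|^2r(k_1)r(k_2),\qquad r(0)=\frac13,\quad r(j)=\frac1{2\pi^2j^2}\ \ (j\ne0).
\]
The \emph{diaphony} $\mathcal F_n$ of a sequence $(x_j)$ in $[0,1)$ is defined by
\[
n^2\mathcal F_n^2=\sum_{k\ne0}\frac1{k^2}\Big|\sum_{j\le n}e^{2\pi ikx_j}\Big|^2.
\]
Fibonacci lattices are conjectured to minimize $L^{\rm per}$. This has been verified for small $N$ \cite{ho}, and linear programming has been applied to small cases in \cite{bnr}. By \cite{hkp}, their extreme and periodic discrepancies are asymptotic to $c_\varphi\sqrt{\log N}$ and $2c_\varphi\sqrt{\log N}$, where
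\[
c_\varphi:=(60\sqrt5\log\varphi)^{-1/2}=0.124455\ldots.
\]

All these quantities are long-range pair energies. For Coulomb and Riesz energies, Petrache and Serfaty \cite{ps} wrote the periodic kernel as a positive integral of mean-zero heat kernels, and bounded the energy of each heat kernel by universal optimality. Our kernel is a product of one-dimensional Coulomb kernels, so we follow their idea with one time variable for each coordinate. For $\#P=N$ and $s\in(0,\infty)^d$, let
\begin{equation}\label{theta}
\Theta_P(s):=\sum_{k\ne0}|\widehat P(k)|^2e^{-\pi\sum_is_i^2k_i^2}
=\frac1{s_1\cdots s_d}\sum_{p,q\in P}\sum_{n\in\Z^d}e^{-\pi\sum_i(p_i-q_i+n_i)^2/s_i^2}-N^2,
\end{equation}
where the second equality is Poisson summation. For $0<\delta\le1$, let
\begin{equation}\label{H}
H_\delta(P):=\frac1{(2\pi)^d}\int_{(0,\delta)^d}\Theta_P(s)\,s_1\cdots s_d\,ds=\sum_{k\ne0}|\widehat P(k)|^2\prod_{i=1}^dm_\delta(k_i),
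\end{equation}
with $m_\delta(j)=\frac1{2\pi}\int_0^\delta e^{-\pi s^2j^2}s\,ds$. Direct integration and the bound $\sum_je^{-\pi s^2j^2}\le1+1/s$ give
\begin{equation}\label{m}
4\pi^2j^2m_\delta(j)\le1,\qquad\sum_{j\in\Z}m_\delta(j)\le\delta.
\end{equation}
The cutoff $\delta$ makes the boundary of the cube negligible, in the following sense.

\begin{lem}\label{lem1}
Suppose that for every $\delta\in(0,1]$,
\begin{equation}\label{hyp}
\liminf_{N\to\infty}\ \inf_{\#P=N}\frac{H_\delta(P)}{(\log N)^{d-1}}\ge\gamma.
\end{equation}
Then $\liminf_{\lambda\to\infty}\mathcal E_d(\lambda)/(\log\lambda)^{d-1}\ge\gamma$.
\end{lem}

After a linear change of variables, $\Theta_P(s)$ is the Gaussian energy of a periodic configuration of density one. We can therefore use the following case of the Cohn--Kumar conjecture \cite{ck}.

\begin{theo}[Cohn--Kumar--Miller--Radchenko--Viazovska \cite{ckmrv}]\label{uo}
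Let $\Lambda$ be the $E_8$ lattice if $d=8$, or the Leech lattice if $d=24$, with covolume one. For every $a>0$ and every periodic set $\mathcal C\subset\R^d$ of density one, the average over $x\in\mathcal C$ of $\sum_{y\in\mathcal C}e^{-a|x-y|^2}$ is at least $\sum_{w\in\Lambda}e^{-a|w|^2}$.
\end{theo}

A computer-assisted proof of the same statement for the triangular lattice appeared recently \cite{oai}. Inserted in the argument of Section \ref{high}, it gives the lower bound $0.1218\ldots$ in Question \ref{q}. One can do better, because a configuration cannot stay triangular while the ratio $s_1/s_2$ varies. We will use a linear programming bound whose sign conditions hold only after integration over this ratio. As a result, our planar theorem does not depend on \cite{oai} and needs no computer.

Several ingredients have earlier sources. Bounding exponential sums from below by the positivity of a kernel is the Cassels--Montgomery method \cite{mont}; a heat kernel version is in \cite{bds}. Auxiliary functions made of Laguerre polynomials and a Gaussian come from \cite{ce}. Integrating theta functions over the ratio $s_1/s_2$ is Hecke's device for real quadratic fields, and related identities were used to bound regulators in \cite{fried}.

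\subsection{Results}

\begin{theo}\label{main}
There is a constant $c$ such that
\[
\lim_{N\to\infty}\frac{L_2(N)}{\sqrt{\log N}}=\lim_{N\to\infty}\frac{L_2^{\rm ext}(N)}{\sqrt{\log N}}=c,
\]
and
\[
0.1241<\frac{\sqrt{0.608}}{2\pi}\le c\le c_\varphi<0.1245.
\]
\end{theo}

Symmetrized Fibonacci lattices thus miss the optimum by a factor of at least $\sqrt2$. Symmetrization serves to remove $D_P-\Pi D_P$, and it doubles the squared norm of what is left. We remove this part at negligible cost, by choosing the points in a thin layer along two sides of the square.

\begin{coro}\label{cor}
Every family of $N$ points in the square satisfies $L^{\rm per}(P)\ge0.2482\sqrt{\log N}$ once $N$ is large. Hence Fibonacci lattices asymptotically minimize $L^{\rm per}$ up to a factor $1.003$. Moreover, every sequence in $[0,1)$ satisfies
\[
\limsup_{n\to\infty}\frac{n\mathcal F_n}{\sqrt{\log n}}\ge2\pi c>0.779.
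\]
\end{coro}

The best earlier constant for the diaphony that we know of is about $0.16$ \cite{kirk}. In higher dimension we obtain the following.

\begin{theo}\label{thd}
For every $d\ge2$,
\[
\liminf_{N\to\infty}\frac{L_d(N)^2}{(\log N)^{d-1}}\ge\frac1{2(2\pi)^d(d-1)!}.
\]
For $d=8$ and $24$, the right-hand side can be replaced by $\frac d2(2\pi^2)^{-d}\sum_{w\in\Lambda\setminus\{0\}}|w|^{-2d}$. The same bounds hold for $L_d^{\rm ext}$.
\end{theo}

The resulting asymptotic constant for $L_d(N)$ exceeds that of \eqref{HM} by a factor of more than $1.6\cdot1.32^d$.

Theorem \ref{main} answers the first half of Question \ref{q} and rules out \eqref{BTY}, but it does not give $c$ in closed form. Its two bounds differ by less than $0.3\%$. We expect that $c=c_\varphi$, and we have not proved this.

\section{Proofs}

\subsection{Proof of Lemma \ref{lem1}}

Let $F=\Pi D_{P,\lambda}$. We may assume $\|F\|_{L^2}\le\sqrt\lambda$. Fix $\ep\in(0,1)$ and put $\ell=1-\ep$. For $a\in[0,\ep)^d$, define
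\[
F_a(x)=F(a+\ell x),\qquad P_a=\ell^{-1}(P-a)\cap[0,1)^d.
\]
On $[0,1]^d$, the difference $F_a-D_{P_a,\lambda\ell^d}$ is a sum of functions, each independent of at least one variable.

For $j\in\Z$, consider the functional
\[
\mathcal T_jf=f(1)-f(0)+2\pi ij\int_0^1f(x)e^{-2\pi ijx}\,dx.
\]
It vanishes on constants, and on $f(x)=x$ if $j\ne0$. For $0\le p<1$, it sends $\1_{x>p}$ to $e^{-2\pi ijp}$. Applying $\mathcal T_{k_1}\otimes\dots\otimes\mathcal T_{k_d}$ to $F_a$ thus gives, for $k\ne0$,
\[
\widehat{P_a}(k)=\sum_{I\subset\{1,\dots,d\}}\widehat{G_I}\big((k_j)_{j\in I}\big)\prod_{j\in I}2\pi ik_j.
\]
Here $G_I$ is the function of $(x_j)_{j\in I}$ obtained from $F_a$ by taking the difference between the values $1$ and $0$ of each other variable. By \eqref{H}, \eqref{m}, Minkowski's inequality and Parseval's identity,
\[
H_\delta(P_a)^{1/2}\le\sum_I\delta^{(d-|I|)/2}\|G_I\|_{L^2}.
\]

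The term with $|I|=d$ is at most $\ell^{-d/2}\|F\|_{L^2}$. For each $x$, the average of $F_a(x)^2$ over $a$ is at most $\ep^{-d}\|F\|_{L^2}^2$. We can therefore choose $a$ so that $\sum_I\|G_I\|_{L^2}\le C_\ep\|F\|_{L^2}$, where $C_\ep$ depends only on $\ep$ and $d$. Then
\[
H_\delta(P_a)^{1/2}\le\big(\ell^{-d/2}+C_\ep\sqrt\delta\big)\|F\|_{L^2},\qquad|\#P_a-\lambda\ell^d|=|G_\emptyset|\le C_\ep\sqrt\lambda.
\]
Apply \eqref{hyp} to $P_a$, and let $\lambda\to\infty$, then $\delta\to0$, then $\ep\to0$. \qed

\subsection{Proof of Theorem \ref{thd}}\label{high}

Put $v=Ns_1\cdots s_d$. Suppose that $\Theta_P(s)\ge N^2\vartheta(v)$ for all $P$ and $s$, with $\vartheta\ge0$. The image under $s\mapsto v$ of the measure $\prod ds_i/s_i$ on $(0,\delta)^d$ is $\frac1{(d-1)!}\log_+^{d-1}(N\delta^d/v)\,dv/v$. Hence
\[
H_\delta(P)\ge\frac1{(2\pi)^d(d-1)!}\int_0^\infty v\,\vartheta(v)\log_+^{d-1}\Big(\frac{N\delta^d}v\Big)\,dv.
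\]
By Fatou's lemma, \eqref{hyp} holds with $\gamma=\frac1{(2\pi)^d(d-1)!}\int_0^\infty v\,\vartheta(v)\,dv$.

Keeping only the terms $p=q$, $n=0$ in \eqref{theta}, and using $\Theta_P\ge0$, we may take $\vartheta(v)=(1/v-1)_+$. Then $\int v\,\vartheta=\frac12$.

For $d=8$ or $24$, let $S=\mathrm{diag}(s_i)$. By continuity we may assume that the points of $P$ are distinct. The set $v^{1/d}S^{-1}(P+\Z^d)$ has density one. Theorem \ref{uo} and Poisson summation on the self-dual lattice $\Lambda$ give
\[
\Theta_P(s)+N^2\ge\frac{N^2}v\sum_{w\in\Lambda}e^{-\pi v^{-2/d}|w|^2}=N^2\sum_{w\in\Lambda}e^{-\pi v^{2/d}|w|^2}.
\]
So we may take $\vartheta(v)=\sum_{w\ne0}e^{-\pi v^{2/d}|w|^2}$, for which $\int v\,\vartheta=\frac{d!}{2\pi^d}\sum_{w\ne0}|w|^{-2d}$. In both cases we conclude by Lemma \ref{lem1} and \eqref{chain}. \qed

\subsection{The lower bound in the plane}\label{low}

From now on $d=2$, and we define $c\ge0$ by
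\begin{equation}\label{defc}
c^2:=\liminf_{\lambda\to\infty}\frac{\mathcal E_2(\lambda)}{\log\lambda}.
\end{equation}
We prove \eqref{hyp} with $\gamma=0.608/(4\pi^2)$. By Lemma \ref{lem1}, this gives $c\ge\sqrt{0.608}/(2\pi)$.

For $\tau\in\R$, define two positive measures on $[0,\infty)$:
\[
\alpha_\tau=\frac1{N^2}\sum_{k\ne0}|\widehat P(k)|^2\,\delta_{\pi(e^\tau k_1^2+e^{-\tau}k_2^2)/N},\qquad
\beta_\tau=\frac1N\sum_{z}\delta_{\pi N(e^{-\tau}z_1^2+e^\tau z_2^2)}.
\]
In the second sum, $z=p-q+n$ runs over the terms of \eqref{theta} other than the $N$ diagonal ones. Let $A_\tau(v)=\int e^{-vu}d\alpha_\tau(u)$ and $B_\tau(v)=\int e^{-vu}d\beta_\tau(u)$. With $s_1^2=ve^\tau/N$ and $s_2^2=ve^{-\tau}/N$, formula \eqref{theta} says that $\Theta_P(s)=N^2A_\tau(v)$ and
\begin{equation}\label{fe}
v\,(1+A_\tau(v))=1+B_\tau(1/v).
\end{equation}
Since $\frac{ds_1ds_2}{s_1s_2}=\frac{d\tau\,dv}{2v}$, definition \eqref{H} gives
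\begin{equation}\label{HI}
8\pi^2H_\delta(P)\ge\int_{-T_0}^{T_0}\mathcal I(\tau)\,d\tau,\qquad
\mathcal I(\tau):=\int_0^{13}vA_\tau(v)\,dv,\quad T_0:=\log\frac{N\delta^2}{13}.
\end{equation}

\emph{Step 1: an identity for fixed $\tau$.}
Write $\langle\psi\rangle=\int\psi(u)e^{-u}d\alpha_\tau$ and $\langle\psi\rangle^*=\int\psi(u)e^{-u}d\beta_\tau$. Using \eqref{fe} for $v<1$, we get $\mathcal I(\tau)=\frac12+\langle f\rangle+\langle g\rangle^*$, where
\[
f(u)=\int_1^{13}ve^{-(v-1)u}\,dv,\qquad g(u)=\int_1^\infty v^{-2}e^{-(v-1)u}\,dv.
\]
For $v=\frac{1+\zeta}{1-\zeta}$, the Laguerre polynomials $\mathsf L_j$ satisfy $(1-\zeta)^{-1}e^{-vu}=\sum_j\mathsf L_j(2u)e^{-u}\zeta^j$. Dividing \eqref{fe} by $1+\zeta$ and differentiating at $\zeta=0$ therefore gives
\[
1+\langle\mathsf L_j(2u)\rangle=(-1)^j\big(1+\langle\mathsf L_j(2u)\rangle^*\big).
\]
For $j\le3$, these relations amount to
\begin{gather*}
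\langle1\rangle=\langle1\rangle^*,\qquad\langle u^2-2u\rangle=\langle u^2-2u\rangle^*,\qquad\langle2u-1\rangle+\langle2u-1\rangle^*=2,\\
\langle2u^3-9u^2+6u\rangle+\langle2u^3-9u^2+6u\rangle^*=0.
\end{gather*}
Set
\begin{gather*}
R_-(u)=115(2u^3-9u^2+6u)-432(2u-1),\qquad R_+(u)=105(u^2-2u)-1340,\\
\sigma=(8000f+R_-+R_+)e^{-u},\qquad\sigma^*=(8000g+R_--R_+)e^{-u}.
\end{gather*}
Then $\langle R_-\rangle+\langle R_-\rangle^*=-864$ and $\langle R_+\rangle=\langle R_+\rangle^*$, so that
\begin{equation}\label{id}
\mathcal I(\tau)=0.608+\frac1{8000}\Big(\int\sigma\,d\alpha_\tau+\int\sigma^*\,d\beta_\tau\Big).
\end{equation}
The functions $\sigma$ and $\sigma^*$ change sign. However, the following is proved in Appendix \ref{app}.

\begin{lem}\label{lem2}
For every $t>0$, both $\int_\R\sigma(t\cosh\tau)\,d\tau$ and $\int_\R\sigma^*(t\cosh\tau)\,d\tau$ are positive.
\end{lem}

\emph{Step 2: integration in $\tau$.}
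Each atom of $\alpha_\tau$ or $\beta_\tau$ has constant mass and moves along a path $u(\tau)=ae^\tau+be^{-\tau}$, with $a,b\ge0$. We claim that, with an absolute constant $C$,
\begin{equation}\label{orbit}
\int_{-T}^T\sigma(u(\tau))\,d\tau\ge-C\big(e^{-u(T)/2}+e^{-u(-T)/2}\big),
\end{equation}
and likewise for $\sigma^*$.

Both functions are $O(e^{-3u/4})$, and are positive outside some interval $[1/U,U]$ with $U>1$. Moreover,
\begin{equation}\label{growth}
u(\tau+\tau')\ge u(\tau)\cosh\tau'\qquad\text{whenever }\tau'u'(\tau)\ge0.
\end{equation}
It follows that a path spends a bounded time in $[1/U,U]$. So the left-hand side of \eqref{orbit} is bounded below, which proves the claim if $u(T)\le U$ or $u(-T)\le U$.

Suppose now that $u(\pm T)>U$. If $u$ is monotone on $[-T,T]$, the integrand is positive. Otherwise $u(\tau)=t\cosh(\tau-\tau_0)$ with $t>0$ and $|\tau_0|<T$. The integral over $\R$ is then positive by Lemma \ref{lem2}, and by \eqref{growth} the two tails are $O(e^{-u(\pm T)/2})$. This proves \eqref{orbit}.

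Integrate \eqref{id} over $[-T,T]$ and apply \eqref{orbit} to each atom; all sums converge absolutely. The errors are bounded by multiples of $A_{\pm T}(\frac12)$ and $B_{\pm T}(\frac12)$. Since $A_\tau$ is decreasing, $A_\tau(\frac12)\le8\,\mathcal I(\tau)$, and \eqref{fe} gives $B_\tau(\frac12)=1+2A_\tau(2)\le1+16\,\mathcal I(\tau)$. Thus
\[
\int_{-T}^T\mathcal I(\tau)\,d\tau\ge1.216\,T-C\big(1+\mathcal I(T)+\mathcal I(-T)\big).
\]
Averaging over $T\in[T_0-\sqrt{T_0},T_0]$ and using \eqref{HI}, we obtain
\[
\big(1+CT_0^{-1/2}\big)\,8\pi^2H_\delta(P)\ge1.216\,(T_0-\sqrt{T_0})-C.
\]
As $T_0\sim\log N$, this is \eqref{hyp} with $\gamma=0.608/(4\pi^2)$.

\subsection{The bound $c\le c_\varphi$}\label{up}

This also follows from \cite{hkp}; we include a short proof. Let
\[
\rho(\xi)=\Big(\frac{\sin\pi\xi}{\pi\xi}\Big)^2.
\]
Let $\Gamma$ be the lattice whose dual is $\Gamma^*=5^{-1/4}\{(\omega,\omega'):\omega\in\Z[\varphi]\}$, where $\omega'$ is the conjugate of $\omega$. It has covolume one. Take $z$ uniform in $\R^2/\Gamma$, and let $P=\lambda^{-1/2}(\Gamma+z)\cap[0,1)^2$.

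A primitive of $e^{2\pi i\xi x}$ has variance $(1-\rho(\xi))/(4\pi^2\xi^2)$ on $[0,1]$. Parseval's identity in $z$, followed by integration in $x$, therefore gives
\[
\E\|\Pi D_{P,\lambda}\|_{L^2}^2=\sum_{k\in\Gamma^*\setminus\{0\}}\frac{(1-\rho(\sqrt\lambda k_1))(1-\rho(\sqrt\lambda k_2))}{16\pi^4k_1^2k_2^2}.
\]
Each nonzero ideal of $\Z[\varphi]$ is principal, with generators $\pm\omega\varphi^j$, $j\in\Z$. If its norm is $n$, the corresponding $k$ satisfy $k_1^2k_2^2=n^2/5$. Since $1-\rho(\xi)\le\min(1,4\xi^2)$, their numerators add up to at most $2\log(\lambda n)/\log\varphi+C$ for $\lambda\ge1$. Using the value $\zeta_{\mathbb Q(\sqrt5)}(2)=2\pi^4/(75\sqrt5)$, we find
\[
\mathcal E_2(\lambda)\le\frac{10\,\zeta_{\mathbb Q(\sqrt5)}(2)}{16\pi^4\log\varphi}\log\lambda+C=c_\varphi^2\log\lambda+C.
\]

\subsection{Proof of Theorem \ref{main}}

In view of \eqref{chain}, \eqref{defc} and Sections \ref{low} and \ref{up}, it remains to prove
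\begin{equation}\label{goal}
\limsup_{N\to\infty}\frac{L_2(N)}{\sqrt{\log N}}\le c.
\end{equation}
We cut a random window out of a much larger, nearly optimal family, and then add a boundary layer. Constants $C$ do not depend on $N$ or on the index $n$ below.

\emph{Step 1: random rescaling.}
Choose $\lambda_n\to\infty$ and $P_n$ such that $F_n=\Pi D_{P_n,\lambda_n}$ satisfies $\|F_n\|_{L^2}^2/\log\lambda_n\to c^2$. Extend $F_n$ periodically from $[0,1)^2$. Let $T_n=\frac12\log\lambda_n-\log\log\lambda_n$, so that $c_n^2:=\|F_n\|_{L^2}^2/(2T_n)\to c^2$. Take independent uniform variables $z\in[0,1)^2$ and $\tau\in[-T_n,T_n]$, and set
\[
\Phi_n(x,y)=F_n\big(z+\lambda_n^{-1/2}(e^\tau x,e^{-\tau}y)\big).
\]
The Fourier coefficients of $F_n$ vanish on the axes. Hence, for a finite signed measure $\chi$ on $\R^2$, Parseval's identity in $z$ gives
\begin{equation}\label{key}
\E\Big|\int\Phi_n\,d\chi\Big|^2\le c_n^2\sup_{\xi_1\xi_2\ne0}\int_\R|\widehat\chi(e^\tau\xi_1,e^{-\tau}\xi_2)|^2\,d\tau.
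\end{equation}

For a half-open interval $I$, let $\eta_I$ equal $-1$ on its left half, $1$ on its right half, and $0$ elsewhere. Define the Haar coefficients
\[
Z_n(I,y)=\frac1{|I|}\int\Phi_n(x,y)\eta_I(x)\,dx,\qquad Z_n'(I,x)=\frac1{|I|}\int\Phi_n(x,y)\eta_I(y)\,dy.
\]
We have $|I|^{-2}|\widehat{\eta_I}(\xi)|^2=\rho(|I|\xi/2)-\rho(|I|\xi)$. So \eqref{key} and Frullani's integral give
\begin{equation}\label{Z}
\E Z_n(I,y)^2\le c_n^2\log2,\qquad\E Z_n'(I,x)^2\le c_n^2\log2.
\end{equation}
The law of $Z_n(I,y)$ depends only on $n$ and $|I|$. Changing $|I|$ amounts to a fixed translation of $\tau$, which changes this law by $o(1)$ in total variation as $n\to\infty$. After passing to a subsequence, all the $Z_n(I,y)$ thus converge in law to one square-integrable variable $Z$. Likewise all the $Z'_n(I,x)$ converge to some $Z'$. Put
\[
\ep(J)=\E(|Z|-J)_+^2+\E(|Z'|-J)_+^2,
\]
which tends to $0$ as $J\to\infty$.

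\emph{Step 2: choice of a window.}
Fix a large $N$. Let $J=\lfloor\log_2N\rfloor$, and define $\ell$ and $h$ by $\ell+h=\sqrt N$ and $h=\ell/J^4$. Let $Q=[0,\ell)^2$, and let $\|\cdot\|_Q$ be the root mean square over $Q$.

Let $G$ be the event that $(x,y)\mapsto z+\lambda_n^{-1/2}(e^\tau x,e^{-\tau}y)$ maps $[-\ell,2\ell]^2$ into $(0,1)^2$. Its probability tends to $1$ as $n\to\infty$, because $\lambda_n^{-1/2}e^{|\tau|}\le1/\log\lambda_n$. On $G$, let $X$ be the preimage of $P_n$. The map has Jacobian $1/\lambda_n$, so for $0\le x,y\le\ell$,
\[
D(x,y):=\#\big(X\cap[0,x)\times[0,y)\big)-xy=\Phi_n(x,y)-\Phi_n(x,0)-\Phi_n(0,y)+\Phi_n(0,0).
\]

Let $\mathcal D_j$ be the set of dyadic subintervals of $[0,\ell)$ of generations $0,\dots,j-1$. For $I$ of generation $J$, we call $I\times[0,\ell)$ a column and $[0,\ell)\times I$ a row. Each column or row $B$ has area less than $2$, and
\begin{equation}\label{count}
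\E\big[\1_G\,\#(X\cap B)^2\big]\le C.
\end{equation}
To see this, rescale a fixed product of smooth bumps to get $\phi\ge\1_B$ supported in the triple of $B$. On $G$ we have $\#(X\cap B)\le\int\phi+\int\Phi_n\,\partial_x\partial_y\phi$. Now apply \eqref{key}: the Fourier transform of the derivative of a bump is bounded and belongs to $L^2(d\xi/|\xi|)$.

Set
\[
\Psi(x,y)=\sum_{I\in\mathcal D_J}Z_n(I,y)\eta_I(x),\qquad b(y)=\frac1\ell\int_0^\ell D(x,y)\,dx,\qquad\bar b=\frac1\ell\int_0^\ell b.
\]
By \eqref{Z} and the orthogonality of the $\eta_I$,
\begin{equation}\label{Psi}
\E\|\Psi\|_Q^2\le Jc_n^2\log2\le c_n^2\log N.
\end{equation}
On $G$, the Haar expansions of $D(\cdot,y)$ and of $b$ read
\begin{equation}\label{haar}
\begin{aligned}
D(x,y)&=b(y)+\Psi(x,y)-\Psi(x,0)+r_1(x,y),\\
b(y)&=\bar b+\sum_{I\in\mathcal D_J}\Big(\frac1\ell\int_0^\ell Z_n'(I,x)\,dx-Z_n'(I,0)\Big)\eta_I(y)+r_2(y).
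\end{aligned}
\end{equation}
At each point, the remainders $r_i$ are bounded by $2$ plus the number of points in one column or row. By \eqref{count}, $\E[\1_Gr_i^2]\le C$ at each point. Evaluate the second line at $y=0$, where $b$ vanishes. In the first line, take $y=\ell$ and compare $x\to\ell$ with $x=0$. Together with \eqref{Z}, this yields
\begin{equation}\label{mean}
\E\big[\1_G\big(\bar b^2+D(\ell,\ell)^2\big)\big]\le CJ^2.
\end{equation}

We now truncate the one-variable terms in \eqref{haar}. Let $[t]$ denote the point of $[-J,J]$ closest to $t$, let $J'=J-\lceil10\log_2J\rceil$, and put
\begin{align*}
a_1(x)&=-\sum_{I\in\mathcal D_{J'}}[Z_n(I,0)]\,\eta_I(x),\\
a_2(y)&=\bar b+\sum_{I\in\mathcal D_{J'}}\Big(\frac1\ell\int_0^\ell[Z_n'(I,x)]\,dx-[Z_n'(I,0)]\Big)\eta_I(y),\\
R(x,y)&=D(x,y)-\Psi(x,y)-a_1(x)-a_2(y).
\end{align*}
On $G$ we have $|Z_n(I,y)-Z_n(I,0)|\le\#(X\cap Q)+\ell^2$, and similarly for $Z_n'$. By \eqref{Z} and \eqref{count}, there is thus a number $K=K(N)$ such that the event
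\[
G'=G\cap\big\{|Z_n(I,y)|\le K\text{ and }|Z_n'(I,x)|\le K\text{ for all }I\in\mathcal D_J,\ x,y\in[0,\ell]\big\}
\]
has probability at least $1-1/J$ for all large $n$. Convergence in law, applied to a bounded continuous function, gives uniformly in $y$
\[
\E\big[\1_{G'}(|Z_n(I,y)|-J)_+^2\big]\le\E\big[\min\big((|Z_n(I,0)|-J)_+^2,K^2\big)\big]\le\ep(J)+o(1)
\]
as $n\to\infty$, and likewise for $Z_n'$. The omitted generations $J',\dots,J-1$ are controlled by \eqref{Z}. Using orthogonality and Jensen's inequality, we conclude that
\begin{equation}\label{R}
\limsup_{n\to\infty}\E\big[\1_{G'}\|R\|_Q^2\big]\le C\big(\log J+J\ep(J)\big).
\end{equation}

Fix $\theta\in(0,1)$. We claim that for $N$ large, and then $n$ large, some outcome in $G'$ satisfies
\begin{equation}\label{good}
\|\Psi\|_Q^2\le(1+\theta)c_n^2\log N,\qquad\|R\|_Q^2\le\theta J,\qquad|\bar b|+|D(\ell,\ell)|\le J^2.
\end{equation}
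Indeed, by \eqref{Psi} and Markov's inequality, the first condition holds with probability at least $\theta/(1+\theta)$. By \eqref{mean} and \eqref{R}, the probability that $G'$ or one of the other two conditions fails is at most $C/J+C(J^{-1}\log J+\ep(J))/\theta$, which tends to $0$ as $N\to\infty$. We fix such an outcome, with $n$ so large that $c_n\le c+\theta$. Then $|a_1|$ and $|a_2|$ are at most $M:=3J^2$.

\emph{Step 3: the boundary layer.}
For $i=1,2$, define nondecreasing integer-valued functions on $[0,\ell)$ by
\[
n_i(x)=\Big\lfloor\sup_{0\le x'\le x}\big(hx'-a_i(x')\big)_+\Big\rfloor.
\]
They satisfy
\begin{equation}\label{ni}
|n_i(x)-hx|\le M+1,\qquad\frac1\ell\int_0^\ell\big(n_i(x)-hx+a_i(x)\big)^2dx\le C.
\end{equation}
The first bound is clear. For the second, note that $a_i$ is constant on each interval of generation $J'$. Hence the integrand is at most $1$, unless $x$ is within $2M/h$ of the left end of its interval. Such $x$ form a proportion at most $2M2^{J'}/(h\ell)\le CJ^{-4}$, and there the integrand is at most $(2M+1)^2\le CJ^4$.

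We extend $X\cap Q$ to the square $[-h,\ell)^2$, which has area $N$. Let $y_j=-h+h\{j\varphi\}$, where braces denote the fractional part. We add the following points:
\begin{itemize}
\item below $Q$, the points $(x_j,y_j)$ for $1\le j\le\max n_1$, where $x_j=\inf\{x:n_1(x)\ge j\}$;
\item to the left of $Q$, the points defined in the same way from $n_2$, with the coordinates exchanged;
\item in the corner $[-h,0)^2$, the points $(-h+(j-1)/h,\,y_j)$ for $1\le j\le h^2$.
\end{itemize}
Let $\widetilde D(x,y)$ be the number of points in $[-h,x)\times[-h,y)$ minus the area of this box.

We recall the classical estimate $|\#\{j\le m:\{j\varphi\}<t\}-mt|\le C\log(m+2)$ for $t\in[0,1]$ \cite[Ch.~2, \S3]{kn}. With \eqref{ni}, it gives $|\widetilde D|\le CJ^2$ almost everywhere outside $Q$. That region has relative area at most $2J^{-4}$, so it contributes $O(1)$ to the mean square of $\widetilde D$. Almost everywhere on $Q$,
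\[
\widetilde D(x,y)=D(x,y)+(n_1(x)-hx)+(n_2(y)-hy)+(\lfloor h^2\rfloor-h^2),
\]
so \eqref{ni} gives $\|\widetilde D-\Psi-R\|_Q\le C$.

By \eqref{good} and \eqref{ni}, the total number of points is $N+O(J^2)$. If there are too few, we add the missing ones so close to $(\ell,\ell)$ that their effect is negligible. If there are too many, we delete the last of the points $(x_j,y_j)$. By \eqref{ni}, these lie within $CJ^2/h$ of the right side. So $\widetilde D$ changes by $O(J^2)$ on a set of relative area $O(J^6/N)$, which is again negligible.

We now have exactly $N$ points. Rescaling them to the unit square and using \eqref{good}, we get
\[
L_2(N)\le\sqrt{1+\theta}\,(c+\theta)\sqrt{\log N}+\sqrt{\theta J}+C
\]
for every large $N$. Letting $N\to\infty$ and then $\theta\to0$ proves \eqref{goal}. \qed

\subsection{Proof of Corollary \ref{cor}}

We have $r(j)\ge2m_1(j)$ for all $j$, and so $L^{\rm per}(P)^2\ge4H_1(P)$. The first statement then follows from Section \ref{low}. The second follows from $c_\varphi/0.1241<1.003$.

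Given a sequence, let $d_n$ be the function $x\mapsto\#\{j\le n:x_j<x\}-nx$ minus its mean. Parseval's identity gives $n\mathcal F_n=2\pi\|d_n\|_{L^2}$. Take $P=\{(x_j,\frac{j-1}N)\}_{j\le N}$. For $\frac{n-1}N<y\le\frac nN$, the function $D_P(\cdot,y)$ minus its mean differs from $d_n$ by at most $1$. Hence $L_2^{\rm ext}(N)\le1+\max_{n\le N}\|d_n\|_{L^2}$, and Theorem \ref{main} gives the last statement. \qed

\appendix

\section{Proof of Lemma \ref{lem2}}\label{app}

Fix $t>0$, and put $y=t^2$ and $u=t\cosh\tau$. Here $\E$ denotes the mean for the probability measure proportional to $e^{-u}d\tau$. We must show that
\[
\Sigma:=\E(8000f+R_-+R_+)>0,\qquad\Sigma^*:=\E(8000g+R_--R_+)>0.
\]

\emph{Moments.}
Let $p=\E u\ge t$. Integrating $\partial_\tau(u^je^{-u}\,t\sinh\tau)$ for $j=0,1,-1$ gives
\[
\E u^2=y+p,\qquad\E u^3=py+y+2p,\qquad\E(u^{-1}+u^{-2})=p/y.
\]
Therefore
\begin{align*}
\E(R_-+R_+)&=230py-700y-854p-908,\\
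\E(R_--R_+)&=230py-910y-644p+1772.
\end{align*}
The variable $w=u-t$ has density proportional to $e^{-w}w^{-1/2}(w+2t)^{-1/2}$ on $(0,\infty)$. Integration by parts gives $\E[w\psi'(w)]=\E[(w-\frac12+\phi(w))\psi(w)]$ for polynomials $\psi$, where $\phi(w)=\frac w{2(w+2t)}$ is nonnegative and increasing. Taking $\psi=1$ shows that $\E w\le\frac12$. Taking $\psi=w-\E w$ shows that $\operatorname{Var}w\le\E w$. With $\kappa=\operatorname{Var}u$, we thus have
\[
t\ge p-\tfrac12,\qquad y=p^2-p+\kappa,\qquad0\le\kappa\le\tfrac12.
\]
Below we write $p=3.3+x$. All decimal numbers are exact.

\emph{Positivity of $\Sigma^*$.}
We have $g(u)=\int_0^\infty\frac{re^{-r}}{u+r}\,dr$. Use $\frac1{u+r}\ge2q-q^2(u+r)$ with $q=(10-r)/40$. This gives $8000g(u)\ge2680-330u$, and so
\begin{align*}
\Sigma^*&\ge230py-910y-974p+4452\\
&=(1137+230x)x^2+(230\kappa-73.9)x+91.71-151\kappa.
\end{align*}
Since $x\ge-3.3$, this is at least $378x^2-74|x|+16$, which is positive.

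\emph{Positivity of $\Sigma$.}
For $u\ge1$,
\begin{equation}\label{tail}
0\le u^{-1}+u^{-2}-f(u)\le14e^{-12}<1/8000.
\end{equation}
Suppose first that $p\le\frac32$. As $f$ is convex and decreasing, $\E f\ge f(\frac32)>1$. As $y\le p^2$, we get $\Sigma\ge8000-1575-1281-908>0$.

Suppose next that $p\ge\frac32$. Then $u\ge t\ge1$, and \eqref{tail} gives
\[
8000\,\E f\ge8000p/y-1\ge2000p-125py-1,
\]
where the last step uses $(y-8)^2\ge0$. Hence
\begin{align*}
\Sigma&\ge105py-700y+1146p-909\\
&=(234.5+105x)x^2+(105\kappa-36.65)x+189.735-353.5\kappa.
\end{align*}
Since $x\ge-1.8$, this is at least $45x^2-37|x|+12$, which is positive. \qed

\end{document}
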